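\documentclass[twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pn}{\mathcal{P}_n}
\newcommand{\e}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\h}{\mathfrak{h}}

\begin{document}
\title{Orthogonal Designs and Polynomial Maps between Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal designs are the classical source of polynomial maps from a sphere to a sphere of smaller dimension. Wood showed in 1968 that every polynomial map $S^n\to S^m$ is constant if $m<2^k\leq n$ for some $k$. The converse has been an open problem, the first undecided case being $S^{48}\to S^{47}$.

We prove the converse in all dimensions. The construction is explicit. It starts from the classical designs of size at most $8$, written with the cubic binary function of Morier-Genoud and Ovsienko, and builds larger designs whose entries are no longer linear. We also construct polynomial self-maps of every Brouwer degree on every sphere. Finally, we show that every continuous self-map of $S^n$, $n\neq1,3$, is a uniform limit of polynomial self-maps.
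\end{abstract}
\begin{IEEEkeywords}
Orthogonal designs, sums of squares, polynomial maps, Hopf construction, Brouwer degree, polynomial approximation.
\end{IEEEkeywords}

\section{Introduction}

The link between sums of squares and maps of spheres goes back to Hopf. A bilinear product $\R^r\times\R^s\to\R^m$ with $|xy|=|x||y|$ gives the quadratic map
$$
S^{r+s-1}\to S^m,\qquad (x,y)\mapsto\left(|x|^2-|y|^2,\,2xy\right).
$$
Complex numbers, quaternions and octonions give the three Hopf fibrations in this way. Wood \cite{Wood} began the general study of polynomial maps between spheres; see \cite[Ch.~13]{BCR} for a survey.

The first question is for which dimensions a nonconstant polynomial map exists. It also arises in geometry: in the work of Ceki\'c and Lefeuvre \cite{CL} on frame flows and isospectral connections, it determines the ranks of the vector bundles to which their method applies.

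Morier-Genoud and Ovsienko \cite{MO} construct orthogonal designs from a sign function of two binary vectors. They go beyond the octonions by keeping linearity in one argument of this function and giving it up in the other. We take their matrices of size at most $8$ as initial data. Our designs show a similar asymmetry: they act linearly on a vector $y$, but are polynomials of high degree in the point of the sphere. The Hopf construction still applies to them, and the Hurwitz--Radon bound does not.

\subsection{Definitions and known results}

Throughout, $n,m\geq1$, and $\Pn$ denotes the ring of real polynomial functions on the unit sphere $S^n\subset\R^{n+1}$.

\begin{defn}
A map $S^n\to S^m$ is \textit{polynomial} if its components belong to $\Pn$. We write $q(n)$ for the least $m$ such that there is a nonconstant polynomial map $S^n\to S^m$.
\end{defn}

\begin{defn}
A \textit{polynomial design} of size $N$ is an $N\times N$ matrix $A$ over $\Pn$ such that
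$$
A^TA=a\,I_N
$$
for some $a\in\Pn$. We then call $a$ an \textit{$N$-norm}.
\end{defn}

To the best of our knowledge, the state of the subject is the following.
\begin{enumerate}
\item
Wood \cite{Wood} proves that $q(n)\geq2^k$ whenever $n\geq2^k$. Compositions of Hopf maps attain this bound for all $n\leq47$. The value of $q(48)$ is unknown, and so is the existence of a nonconstant polynomial map $S^{48}\to S^{47}$; see \cite{CL}.
\item
Yiu \cite{Yiu} solves the corresponding problem for homogeneous quadratic maps. In particular, there is no nonconstant map $S^{48}\to S^{47}$ of this kind, so the Hopf map of a real bilinear formula cannot settle the question. The recent bilinear formulas of Hrube\v{s} \cite{Hru} and of Zhang and Zhu \cite{ZZ} have complex coefficients.
\item
Polynomial self-maps of $S^n$ of Brouwer degree $d$ exist if $n$ is odd (Wood \cite{Wood}) and if $d$ is odd (Turiel \cite{Tur}). The case where $n$ and $d\neq0$ are both even is left open there, already for $n=d=2$.
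\item
Bochnak and Kucharz \cite{BK} prove that a map between spheres can be approximated by \textit{regular} maps if it is homotopic to one, and that regular self-maps of $S^n$ are dense. Regular maps may have denominators. For polynomial maps, density is classical for loops in a compact semisimple group \cite[\S3.5]{PS}.
\end{enumerate}

\subsection{Main results and organization of the paper}

We prove three statements.
\begin{enumerate}
\item[\textbullet]
Wood's obstruction is the only one:
$$
q(n)=2^{\lfloor\log_2n\rfloor}\qquad\text{for all }n.
$$
For example, there is a nonconstant quartic map $S^{48}\to S^{32}$.
\item[\textbullet]
Every element of $\pi_n(S^n)$ has a polynomial representative.
\item[\textbullet]
Polynomial maps are dense among the continuous maps $S^n\to S^m$ if $m>n$, and if $m=n\neq1,3$.
\end{enumerate}

Section \ref{Des} introduces the designs and the operations on them. Section \ref{Red} describes a reduction procedure which computes $q(n)$. Section \ref{Deg} constructs self-maps of prescribed degree, and Section \ref{App} treats approximation. The computation of the degrees and the proof of the approximation theorem are given in the Appendices.

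\section{General construction of polynomial designs}\label{Des}

\subsection{The initial designs}

For $u,v\in\Z_2^r$, the function of \cite{MO} is
$$
f(u,v)=\sum_{i<j<k}(u_iu_jv_k+u_iv_ju_k+v_iu_ju_k)+\sum_{i\leq j}u_iv_j.
$$
It is linear in $v$ and satisfies $f(u+v,v)=f(u,v)+f(v,v)$. Moreover, $f(v,v)=1$ unless the weight of $v$ is divisible by $4$.

Given a vector $x=(x_u)_{u\in\Z_2^r}$, let $G(x)$ be the matrix with entries
$$
G(x)^{w,v}=(-1)^{f(v+w,v)}\,x_{v+w},\qquad v,w\in\Z_2^r.
$$
If $r\leq3$, no nonzero vector has weight divisible by $4$, and \cite[Theorem~1]{MO} gives
\begin{equation}\label{G}
G(x)^TG(x)=|x|^2I_{2^r}.
\end{equation}
Indeed, take $d\neq0$ and $u'=u+d$. In the scalar product of the columns $v$ and $v+d$, the monomial $x_ux_{u'}$ occurs twice. The two signs are opposite, because $f(u,d)+f(u',d)=f(d,d)=1$.

\subsection{Operations on norms}

For $c\in\Pn$ and a square matrix $A$, put
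$$
D(c,A)=\begin{pmatrix}cI&A\\-A^T&cI\end{pmatrix}.
$$
This is the usual doubling of an orthogonal design.

\begin{lem}\label{Op}
Let $a$ be an $N$-norm.

(i) If $b$ is an $N'$-norm and $N$ divides $N'$, then $4ab$ is an $N'$-norm.

(ii) For every $c\in\Pn$, the function $c^2+a$ is a $2N$-norm.
\end{lem}

\begin{IEEEproof}
Let $A$ and $B$ be designs for $a$ and $b$. For (i), take $2\diag(A,\ldots,A)B$. For (ii), note that at each point $A$ is a scalar multiple of an orthogonal matrix, so that $AA^T=aI$ as well. Hence $D(c,A)^TD(c,A)=(c^2+a)I$.
\end{IEEEproof}

Over a field, Pfister's doubling \cite{Pfi} shows that a sum of two $N$-norms is a $2N$-norm, but it requires a division. We will merge two norms without dividing, at the price of changing the other terms of an identity.

\subsection{Admissible systems}

Let $\Delta^l$ be the simplex of all $(b_0,\ldots,b_l)$ with $b_i\geq0$ and $\sum b_i=1$.

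\begin{defn}
A tuple $(c;a_1,\ldots,a_l)$ of elements of $\Pn$, $l\geq1$, is an \textit{admissible system} of sizes $(N_1,\ldots,N_l)$ if
\begin{enumerate}
\item each $a_i$ is an $N_i$-norm;
\item the map $(c^2,a_1,\ldots,a_l)$ sends $S^n$ onto $\Delta^l$.
\end{enumerate}
The functions $a_i$ are called the \textit{blocks} of the system.
\end{defn}

The next lemma is the Hopf construction in the form that we need. We call it a \textit{Hopf move} with \textit{pivot} $X$.

\begin{lem}\label{Hopf}
Suppose that $(X,Y_1,\ldots,Y_l)$ sends $S^n$ onto $\Delta^l$, that $X$ is an $N$-norm, and that each $Y_i$ is an $N_i$-norm with $N_i$ divisible by $N$. Then
$$
\boxed{\;(1-2X;\;4XY_1,\ldots,4XY_l)\;}
$$
is an admissible system of sizes $(N_1,\ldots,N_l)$.
\end{lem}

\begin{IEEEproof}
The sizes are given by Lemma \ref{Op}(i). Since $(1-2X)^2+4X(1-X)=1$, the new map takes values in $\Delta^l$.

Given $(b_0,\ldots,b_l)\in\Delta^l$, put $s=(1+\sqrt{b_0})/2$. Then $4s(1-s)=1-b_0$, so the point $(s,b_1/4s,\ldots,b_l/4s)$ lies in $\Delta^l$. It is the value of $(X,Y_1,\ldots,Y_l)$ at some point of $S^n$, and there the new map takes the value $(b_0,\ldots,b_l)$.
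\end{IEEEproof}

A map onto a simplex remains onto when we permute its components or replace several of them by their sum. We will use this without further comment.

\section{Reduction from $S^n$ to $S^{2^k}$}\label{Red}

In this section, $2^k\leq n<2^{k+1}$. We describe a procedure which halves the number of blocks while doubling their size, and then work out the case $n=48$.

\subsection{The general procedure}

STEP 1:
Put $N_0=\min(8,2^k)$ and write $n=N_0l_0+\rho$ with $0\leq\rho<N_0$. Divide the coordinates $x_{\rho+1},\ldots,x_n$ into $l_0$ groups of $N_0$, and let $Y_i$ be the sum of the squares in the $i$-th group. By (\ref{G}), every sum of at most $N_0$ squares is an $N_0$-norm.

If $\rho=0$, take the system $(x_0;Y_1,\ldots,Y_{l_0})$. If $\rho>0$, make a Hopf move with pivot $x_0^2+\cdots+x_\rho^2$. In both cases we have an admissible system with $l_0$ blocks of size $N_0$.

\medskip
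STEP 2:
Suppose that we have an admissible system with $l\geq2$ blocks of size $N$. We transform it by moves during which every block has size $N$ or $2N$.

\medskip\noindent
\textbf{Case I}: at least two blocks, say $a_1$ and $a_2$, have size $N$. Apply Lemma \ref{Hopf} with
$$
X=a_1,\qquad (Y_1,Y_2,\ldots)=(c^2+a_2,\,a_3,\ldots).
$$
By Lemma \ref{Op}(ii), $Y_1$ is a $2N$-norm. The new system is
$$
\left(1-2a_1;\;4a_1(c^2+a_2),\;4a_1a_3,\ldots\right).
$$
Two blocks of size $N$ have been replaced by one of size $2N$. The other blocks keep their sizes, because the pivot has size $N$.

\medskip\noindent
\textbf{Case II}: exactly one block, say $a_1$, has size $N$. Apply Lemma \ref{Hopf} with
$$
X=c^2+a_1,\qquad (Y_1,Y_2,\ldots)=(a_2,a_3,\ldots).
$$
All these functions are $2N$-norms. The block $a_1$ disappears and the others keep their size.

\medskip
We make $\lfloor l/2\rfloor$ moves of the first kind, followed by one move of the second kind if $l$ is odd. The result is an admissible system with $\lfloor l/2\rfloor$ blocks of size $2N$.

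\medskip
STEP 3:
Repeat Step 2 until only one block remains. Since $2^k/N_0\leq l_0<2^{k+1}/N_0$, this block has size $2^k$. We thus have $c\in\Pn$ and a design $A$ of size $2^k$ with
$$
A^TA=(1-c^2)I.
$$
Let $F=(c,Ae_1)$, where $e_1$ is the first basis vector. Then $F$ maps $S^n$ to $S^{2^k}$. It is nonconstant, because $c^2$ takes every value in $[0,1]$.

We have made $\lceil n/N_0\rceil-1\leq\lceil n/8\rceil$ Hopf moves. The initial data are linear, and each move at most doubles the largest algebraic degree of $c$ and of the entries of the designs. Together with Wood's obstruction, recalled in Section \ref{WoodSec}, this proves our main result.

\begin{thm}\label{Main}
Let $2^k\leq n<2^{k+1}$. A nonconstant polynomial map $S^n\to S^m$ exists if and only if $m\geq2^k$. It can then be chosen of algebraic degree at most $2^{\lceil n/8\rceil}$.
\end{thm}

\begin{cor}
A nonconstant polynomial map $S^n\to SO(r)$ exists if and only if $r>2^k$.
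\end{cor}

Indeed, some column of such a map is a nonconstant map to $S^{r-1}$. Conversely, one multiplies the reflection $I-2FF^T$ by a constant reflection.

\subsection{A quartic map from $S^{48}$ to $S^{32}$}

In the last move only the pivot has to be a norm; the other term may be any sum of $2^k$ squares. For $n=48$ this allows us to finish in two moves.

Write a point of $S^{48}$ as $(c,y_1,\ldots,y_6)$, with $c\in\R$ and $y_i\in\R^8$. Put $X=c^2+|y_1|^2$ and
$$
\begin{array}{rcl}
L&=&D\left(c,G(y_1)\right),\\[3pt]
M&=&D\left(1-2X,\;2L\diag(G(y_2),G(y_2))\right),\\[3pt]
v&=&2\diag(L,L)\,(y_3,y_4,y_5,y_6)^T\in\R^{32}.
\end{array}
$$
The matrices $L$ and $M$ have sizes $16$ and $32$. On the sphere, $|v|^2=4X(1-X-|y_2|^2)$, and therefore
$$
M^TM=\left((1-2X)^2+4X|y_2|^2\right)I=(1-|v|^2)I.
$$
It follows that
$$
F=\left(1-2|v|^2,\;2Mv\right)
$$
maps $S^{48}$ to $S^{32}$. Its components have degree at most $4$. It is nonconstant, since $|v|^2$ takes both values $0$ and $1$.

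\section{Self-maps of prescribed degree}\label{Deg}

The second construction places a map of odd degree in a moving frame on the sphere. The frame has a pole, which we cancel by making the map sufficiently flat there.

\subsection{The general construction}

Let $\nu$ be even and $d\geq1$. Following Wood, define a homogeneous polynomial map of $\R^\nu=\R\times\R^{\nu-1}$ by
$$
W_d(u,v)=\left(\mathrm{Re}\,(u+i|v|)^d,\;\frac{\mathrm{Im}\,(u+i|v|)^d}{|v|}\,v\right).
$$
It satisfies $|W_d(y)|=|y|^d$ and has Brouwer degree $d$ on $S^{\nu-1}$. This settles the odd-dimensional spheres.

Now let $n$ be even and let $d\geq1$ be odd. Write $x=(c,y)\in S^n$, with $c\in\R$ and $y\in\R^n$. Let $J$ be multiplication by $i$ on $\R^n=\C^{n/2}$.

\medskip
STEP 1:
Let $a(c)$ be the polynomial with $a(\pm1)=\pm1$ whose derivative is a positive multiple of
$$
(1-c)^{d-1}(1+c)^{d+1}.
$$
Both exponents are even, so $a$ is strictly increasing on $\R$. The only real root of $1-a$ is $c=1$, of order $d$, and the only real root of $1+a$ is $c=-1$, of order $d+2$. Hence
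$$
1-a^2=(1-c)^d(1+c)^{d+2}\sigma(c)
$$
with $\sigma>0$ on $\R$. Write $\sigma=\sigma_1^2+\sigma_2^2$ in $\R[c]$ and put
$$
w=\left(\sigma_1(c)+\sigma_2(c)J\right)W_d(y).
$$
Since $|y|^2=1-c^2$, we obtain
\begin{equation}\label{Unit}
a^2+(1+c)^2|w|^2=1.
\end{equation}
Thus $\Phi=(a,(1+c)w)$ is a polynomial self-map of $S^n$. This step is a variant of the construction of Turiel \cite{Tur}.

\medskip
STEP 2:
Put
$$
\tau=\left(-(1+c)\langle y,w\rangle,\;(1+c)w-\langle y,w\rangle y\right).
$$
Expanding and using $|y|^2=1-c^2$, we find
$$
\langle\tau,x\rangle=0,\qquad|\tau|^2=(1+c)^2|w|^2.
$$
By (\ref{Unit}), the formula $\Psi(x)=a\,x+\tau$ defines a second polynomial self-map of $S^n$.

\begin{thm}\label{Degree}
The maps $\Phi$ and $\Psi$ have Brouwer degrees $d$ and $d-1$, respectively. Consequently, for every $n\geq1$, every integer is the degree of a polynomial self-map of $S^n$.
\end{thm}

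\subsection{A map of degree two on $S^2$}

On $S^2$ there is a shorter formula. For $(z_1,z_2)\in S^3\subset\C^2$, put $\ell=z_2\left(|z_1|^2-e^{2\pi i/3}\right)$ and
$$
p_1=\ell z_1+z_1^3\bar z_2,\qquad p_2=\ell z_2-z_1^3\bar z_1.
$$
With $t=|z_1|^2$, we have
$$
|p_1|^2+|p_2|^2=|\ell|^2+t^3=(1-t)(1+t+t^2)+t^3=1.
$$
Multiplying $(z_1,z_2)$ by a unit complex number $\lambda$ multiplies $(p_1,p_2)$ by $\lambda^2$. Therefore $\left(|p_1|^2-|p_2|^2,\,2p_1\bar p_2\right)$ is a polynomial, of degree at most $4$, in the products $z_j\bar z_k$. These are affine functions on the base $S^2$ of the Hopf fibration. The resulting self-map of $S^2$ pulls the Hopf bundle back to its square, so it has Brouwer degree $2$.

\section{Approximation}\label{App}

Once nonconstant polynomial maps exist, there are many of them.

\begin{thm}\label{Approx}
Let $m\geq\max(2,q(n))$, and let $(n,m)\neq(3,2),(3,3)$. A continuous map $S^n\to S^m$ is a uniform limit of polynomial maps $S^n\to S^m$ if and only if it is homotopic to a polynomial map.
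\end{thm}

For $m>n$, every map is homotopic to a constant. For $m=n$, homotopy classes are determined by the degree, and Theorem \ref{Degree} applies.

\begin{cor}
If $m>n$, or if $m=n\neq1,3$, then every continuous map $S^n\to S^m$ is a uniform limit of polynomial maps $S^n\to S^m$.
\end{cor}

The corollary fails for $m=n=1$, where the only polynomial maps are $z\mapsto\lambda z^d$. We do not know whether Theorem \ref{Approx} holds in the two excluded cases. Our proof would cover them if some polynomial self-map of $S^3$ were neither even nor odd. Nor do we determine which classes of $\pi_n(S^m)$ are polynomial when $q(n)\leq m<n$.

\section{Appendices}

\subsection{Wood's obstruction}\label{WoodSec}

We recall the argument of \cite{Wood}. Suppose that $m<2^k\leq n$ and that $F:S^n\to S^m$ is polynomial and nonconstant. After restriction to a suitable great sphere, we may assume that $n=2^k$. Put $Q=x_0^2+\cdots+x_n^2$.

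Represent $F$ by polynomials of the least possible maximal degree $\delta>0$, and let $F_0,\ldots,F_m$ be their homogeneous parts of degree $\delta$. By minimality, $Q$ does not divide all the $F_i$. However, $Q-1$ divides $|F|^2-1$, so $Q$ divides $\sum F_i^2$. Hence $-1$ is a sum of $m$ squares in the fraction field of $\R[x_0,\ldots,x_n]/(Q)$. By Pfister's theorem \cite{Pfi}, at least $2^k$ squares are needed to represent $-1$ in this field, a contradiction.

\subsection{Proof of Theorem \ref{Degree}}

We first check the degree of $W_d$. For $\nu=2$ it is the map $z\mapsto z^d$. For $\nu\geq4$, it sends $(\cos\theta,\omega\sin\theta)$ to $(\cos d\theta,\omega\sin d\theta)$, where $\omega\in S^{\nu-2}$. A generic point has $d$ preimages. At each of them the Jacobian $d\,(\sin d\theta/\sin\theta)^{\nu-2}$ is positive, since $\nu$ is even.

Let $n$ be even. Use $y$ as a coordinate near the pole $o=(1,0)$, and put $P=2(\sigma_1(1)+\sigma_2(1)J)$. The matrices $P$ and $-P$ both have positive determinant. Near $o$ we have
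$$
c=1+O(|y|^2),\qquad a=1+O(|y|^{2d}).
$$
In this coordinate, therefore,
$$
\begin{array}{rcl}
\Phi(y)&=&PW_d(y)+O(|y|^{d+2}),\\[3pt]
y-\Psi(y)&=&-PW_d(y)+O(|y|^{d+2}).
\end{array}
$$
Since $|PW_d(y)|$ is a positive multiple of $|y|^d$, both expressions have local degree $d$ at $y=0$.

On the sphere, $a=1$ holds only at $o$. So $o$ is the only preimage of $o$ under $\Phi$, and $\deg\Phi=d$. Since $\langle\Psi(x),x\rangle=a$, the point $o$ is also the only fixed point of $\Psi$, and its index is $d$. As $n$ is even, the Lefschetz--Hopf formula gives
$$
1+\deg\Psi=d.
$$

The maps $W_d$, $\Phi$, $\Psi$ and the constants realize every nonnegative degree on every sphere. Composition with a reflection gives the negative degrees.

\subsection{A self-map which is neither even nor odd}

We use the following result, see \cite{HS}: a symmetric $j\times j$ matrix over $\R[s]$ which is positive semidefinite for every real $s$ equals $B^TB$ for some $(j+1)\times j$ matrix $B$ over $\R[s]$.

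\begin{lem}\label{Parity}
For $n\geq5$, there are a polynomial self-map $\varphi$ of $S^n$ and a point $x$ such that $\varphi(-x)\neq\pm\varphi(x)$.
\end{lem}

\begin{IEEEproof}
Write $x=(s,y,z)\in\R\times\R^{n-4}\times\R^4$ and $t=|z|^2$. For small $\e>0$, put
$$
\gamma=2s^2+s+1,\quad b=1-\e t\gamma,\quad c=s-\e ts(\gamma-1).
$$
Expansion gives the identity
\begin{equation}\label{Three}
c^2+b^2(1-s^2-t)+t\,\Sigma=1
\end{equation}
in $\R[s,t]$, where $\kappa=(s+1)\gamma+s^2$ and
$$
\Sigma=\e^2\gamma^2t^2-(2\e\gamma+\e^2\kappa)\,t+1+2\e(\gamma-s^2).
$$
The discriminant of $\Sigma$ with respect to $t$ is
$$
\e^3\left(\e\kappa^2-4\gamma(\gamma-s)(\gamma+s)\right).
$$
The three quadratics $\gamma$, $\gamma-s$ and $\gamma+s$ are positive on $\R$, and $\kappa$ has degree $3$. For small $\e$, the discriminant is thus negative for all real $s$.

The $2\times2$ matrix of $\Sigma$, regarded as a quadratic form in $(1,t)$, is then positive definite for all $s$. By the quoted result, $\Sigma=|p|^2$ for some $p\in\R[s,t]^4$, one component being zero. By (\ref{G}) and (\ref{Three}),
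$$
\varphi(s,y,z)=\left(c,\;b\,y,\;G(p)z\right)
$$
maps $S^n$ to itself.

Take a point at which $s$, $y$ and $z$ are nonzero. Then $b(s,t)-b(-s,t)=-2\e ts\neq0$, while $b(s,t)+b(-s,t)>0$ for small $\e$. Comparing the middle components gives $\varphi(-x)\neq\pm\varphi(x)$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{Approx}}

Uniformly close maps into a sphere are homotopic, so the condition is necessary. For the converse, we first separate points.

\begin{lem}\label{Sep}
Under the assumptions of Theorem \ref{Approx}, for any distinct $x,x'\in S^n$ there is a polynomial map $F:S^n\to S^m$ with $F(x)\neq\pm F(x')$.
\end{lem}

\begin{IEEEproof}
\textbf{Case I}: $m\geq q(n+1)$. Take a nonconstant polynomial map $F':S^{n+1}\to S^m$. Since the sphere is connected, there are points $p,p'$ with
$$
0<|p-p'|\leq|x-x'|,\qquad F'(p)\neq\pm F'(p').
$$
Put $\lambda=|p-p'|/|x-x'|$. The embedding $u\mapsto(\lambda u,\sqrt{1-\lambda^2})$ of $S^n$ into $S^{n+1}$, followed by a suitable orthogonal map, sends $x,x'$ to $p,p'$. We compose it with $F'$.

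\textbf{Case II}: $q(n)\leq m<q(n+1)$. By Theorem \ref{Main}, $n+1$ is a power of two and $m\leq n$. The assumptions then give $n\geq7$.

Write $u\sim u'$ if $F(u)=\pm F(u')$ for every polynomial map $F:S^n\to S^m$. This equivalence relation is preserved by all polynomial self-maps of $S^n$, in particular by $O(n+1)$.

Suppose that two points at an angle $\theta\in(0,\pi)$ are equivalent. Then so are any two points at this angle. The points at angle $\theta$ from a fixed point are thus mutually equivalent, and they include pairs at every sufficiently small distance. Hence all sufficiently close points are equivalent, and so all points are. This contradicts the existence of a nonconstant $F$.

Thus $u\sim u'$ implies $u'=\pm u$. If $u\sim-u$ for one point, then this holds for every point. It follows that $\varphi(u)\sim\varphi(-u)$ for all $u$, which contradicts Lemma \ref{Parity}.
\end{IEEEproof}

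The rest of the proof adapts the Lie algebra argument used for polynomial loops in \cite[\S3.5]{PS}. Put $N=m+1\geq3$. Let $H$ be the uniform closure of the group of polynomial maps $S^n\to SO(N)$, and let
$$
\h=\left\{\xi\in C(S^n,\so(N)):\;e^{t\xi}\in H\text{ for all }t\in\R\right\}.
$$
In the Banach algebra of continuous matrix functions, we have
$$
\begin{array}{rcl}
e^{\xi+\eta}&=&\lim\limits_{j\to\infty}\left(e^{\xi/j}e^{\eta/j}\right)^j,\\[6pt]
e^{[\xi,\eta]}&=&\lim\limits_{j\to\infty}\left(e^{\xi/j}e^{\eta/j}e^{-\xi/j}e^{-\eta/j}\right)^{j^2}.
\end{array}
$$
So $\h$ is a closed Lie algebra. It contains the constants and is invariant under conjugation by every polynomial map $S^n\to O(N)$.

Put $E_{ij}=e_ie_j^T-e_je_i^T$ and
$$
\mathcal A=\{h\in C(S^n,\R):\;hE_{12}\in\h\}.
$$
For $\xi\in\h$ and $i\neq j$, summation over all matrices $\delta=\diag(\delta_1,\ldots,\delta_N)$ with entries $\pm1$ gives
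$$
\xi_{ij}E_{ij}=2^{-N}\sum_\delta\delta_i\delta_j\;\delta\xi\delta\;\in\h.
$$
Conjugating by permutation matrices, we see that $\h$ consists exactly of the skew-symmetric matrices with entries in $\mathcal A$. Since $[hE_{12},h'E_{23}]=hh'E_{13}$, the space $\mathcal A$ is a closed algebra containing the constants.

This algebra separates points. Given $x\neq x'$, take $F$ from Lemma \ref{Sep} and put $g=I-2FF^T$. For every constant $\xi\in\so(N)$, the entries of $g\xi g$ lie in $\mathcal A$. If all of them agreed at $x$ and $x'$, then $g(x')g(x)$ would commute with $\so(N)$, whence $g(x)=\pm g(x')$. Both matrices have trace $N-2>0$, so they would be equal. This would give $F(x)=\pm F(x')$, which is false.

By the Stone--Weierstrass theorem, $\mathcal A=C(S^n,\R)$. Hence $e^\xi\in H$ for every continuous $\xi:S^n\to\so(N)$.

Finally, let $\psi:S^n\to S^m$ be homotopic to a polynomial map $F$. For $u,v\in S^m$ at an angle $\theta<\pi$, the matrix
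$$
\xi(u,v)=\frac{\theta}{\sin\theta}\left(vu^T-uv^T\right)
$$
depends continuously on $(u,v)$ and satisfies $e^{\xi(u,v)}u=v$. Subdividing the homotopy, we can therefore write
$$
\psi=e^{\xi_j}\cdots e^{\xi_1}F
$$
with continuous $\xi_i$. The product of the exponentials lies in $H$, so it is a uniform limit of polynomial maps $g_i:S^n\to SO(N)$. The polynomial maps $g_iF:S^n\to S^m$ converge uniformly to $\psi$. Theorem \ref{Approx} is proved.

\end{document}
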